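\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage{enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hb}{\overline{\mathbb{H}}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}\newtheorem{remark}{Remark}

\begin{document}
\title{Stabilization of monotone shear flows at all large Reynolds numbers by a single finite-dimensional feedback}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

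\begin{abstract}
At a fixed viscosity $\nu$, a steady Navier--Stokes flow can be locally stabilized by a finite-dimensional feedback. The known controllers depend on $\nu$, and their behavior as $\nu\to0$ is not understood. We remove this dependence for all smooth strictly monotone shear flows in a two-dimensional periodic channel with no-slip walls, including those that are Kelvin--Helmholtz unstable. One finite-dimensional linear output feedback, with actuators and sensors in an arbitrarily small open set, stabilizes the nonlinear flow for every sufficiently small $\nu$. It is designed from the inviscid equation alone. The basin of attraction contains a ball of radius $c\nu^{1/2}$, the control energy is bounded uniformly in $\nu$, and the nonzero modes decay at a rate of order $\nu^{1/3}$. We also show that this rate cannot be improved.
\end{abstract}

\textbf{Keywords:} Feedback stabilization, reduced-order compensator, Navier--Stokes equations, vanishing viscosity, inviscid damping, enhanced dissipation.

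\medskip

\textbf{AMS subject classifications:} 93D15, 93C20, 76D55, 76E05, 35Q30.

\section{Introduction and main result}

Local feedback stabilization of steady Navier--Stokes flows is well understood when the viscosity $\nu$ is fixed. One separates finitely many unstable modes from an exponentially stable remainder and treats the former by pole placement or by a Riccati equation (see \cite{BT,BaTa} for internal controls and \cite{Fursikov,Raymond} for boundary controls). For channel flows there are also spectral designs \cite{Barbu,Munteanu} and backstepping designs \cite{VK,Krstic}, which can be carried out at any given Reynolds number.

All these controllers depend on $\nu$. For example, the band of actuated wavenumbers in the recent design \cite{Krstic} for Poiseuille flow grows at least linearly with the Reynolds number, and the number of actuators suggested in \cite{Rodrigues} for general target trajectories is a negative power of $\nu$. The difficulty is that the spectral gap closes as $\nu\to0$. In the limit the stable remainder is replaced by continuous spectrum on the imaginary axis, which finitely many bounded actuators cannot move. Since flow control is meant for large Reynolds numbers, the following question arises. \emph{Can one fixed finite-dimensional controller stabilize an unstable flow for all small viscosities, and how large are the perturbations that it suppresses?}

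Without control, the second half of the question is the transition threshold problem. Between no-slip walls, Chen, Li, Wei and Zhang \cite{CLWZ} proved that Couette flow is stable under $H^2$ perturbations of size $c\nu^{1/2}$. The linear theory was extended in \cite{CWZ} to monotone profiles whose Rayleigh operator has no eigenvalue (see also \cite{AH,Jia}). Li, Shen and Zhang \cite{LSZ} recently obtained the threshold $\nu^{1/2}$ for convex or concave monotone profiles evolving by the heat equation. These results require the inviscid flow to be spectrally stable.

We answer the question positively for \emph{every} smooth strictly monotone profile, with no spectral assumption. The closed loop has the threshold and the decay rate known for Couette flow. To our knowledge, this is the first proof that a fixed controller with finitely many localized actuators and sensors stabilizes an inviscidly unstable flow uniformly in the Reynolds number.

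\medskip

The rest of this section describes the setting, the result and the plan of the proof. Section \ref{sec:lin} establishes estimates for the transport-diffusion part of the linearized flow. Section \ref{sec:proof} passes to the inviscid limit and proves the main theorem. Open questions are listed in Section \ref{sec:ccl}. Appendix \ref{app} contains the abstract construction of the compensator.

\subsection{General setting and assumptions}
Let $L>0$, $\T=\R/L\mathbb Z$, $\Omega=\T\times(0,1)$ and $\rho(y)=\min(y,1-y)$. The field $(b(y),0)$ is a steady Navier--Stokes flow with wall velocities $b(0)$, $b(1)$ and force $(-\nu b'',0)$. A controlled perturbation $w=(w^x,w^y)$ satisfies
\begin{equation}\label{NS}
\begin{split}
&\partial_tw+b\,\partial_xw+(b'w^y,0)+w\cdot\nabla w+\nabla p=\nu\Delta w+\sum_{j=1}^m u_j(t)g_j,\\
&\dive w=0,\qquad w|_{y=0,1}=0,\qquad w(0)=w^\ini,
\end{split}
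\end{equation}
with periodic pressure. We assume the following.
\begin{enumerate}[label=$\bf (H_\arabic*)$]
\item\label{H1} The profile $b$ belongs to $C^\infty([0,1])$, and $b'>0$ on $[0,1]$.
\item\label{H2} The control region $\omega=\omega_1\times\omega_2\subset\Omega$ is a nonempty open rectangle, of arbitrary size and position.
\end{enumerate}
The actuators $g_j$ are chosen in the space $\mathcal G$ of fields in $C_c^\infty(\omega;\R^2)$ whose mean in $x$ vanishes for every $y$.

Put $\Lambda=\frac{2\pi}{L}\mathbb Z\setminus\{0\}$ and expand functions as $f=\sum_{k\in\Lambda\cup\{0\}}f_k(y)e^{ikx}$. We write
$$
w=(\overline w(y),0)+w_{\neq},\qquad w_{\neq}=(\partial_y\psi,-\partial_x\psi),\qquad \eta=\curl w=\partial_yw^x-\partial_xw^y,
$$
where $\psi$ has zero mean in $x$. With $\Delta_k=\partial_y^2-k^2$, system \eqref{NS} is equivalent to
\begin{align}
\partial_t\eta_k+ikb\eta_k-\nu\Delta_k\eta_k&=ikb''\psi_k+\sum_ju_j(\curl g_j)_k-(\dive(\eta w))_k,\label{modes}\\
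\partial_t\overline w-\nu\partial_y^2\overline w&=-(w^y\eta)_0,\label{mean}
\end{align}
where $k\in\Lambda$, $\eta_k=\Delta_k\psi_k$, $\psi_k\in H^2_0(0,1)$ and $\overline w\in H^1_0(0,1)$. Initial data are divergence-free fields in $H^1_0(\Omega)$, measured by
$$
\tn{w}=\sum_{k\in\Lambda\cup\{0\}}\Vert(\curl w)_k\Vert_{L^2(0,1)}\leq C\Vert w\Vert_{H^2(\Omega)}.
$$

\subsection{The Rayleigh equation}
Without viscosity, control and nonlinearity, the normal modes $e^{\lambda t+ikx}\psi(y)$ solve
\begin{equation}\label{rayleigh}
(\lambda+ikb)\Delta_k\psi=ikb''\psi,\qquad\psi(0)=\psi(1)=0.
\end{equation}
Assumption \ref{H1} allows solutions with $\Real\lambda>0$. For instance, the mixing layer $b(y)=\tanh((y-\frac12)/a)$ has arbitrarily many unstable wavenumbers when $a$ is small (see \cite{Lin}). It also allows eigenvalues embedded in the continuous spectrum, and the controller has to deal with these as well.

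\subsection{Main result}
\paragraph{Closed-loop system.} We measure the $m$ local averages $Y_j=\int_\Omega w\cdot g_j$ and feed them into a linear compensator with state $\xi\in\R^N$:
\begin{equation}\label{comp}
\boxed{\dot\xi=A_c\xi+B_cY,\qquad u=C_c\xi,\qquad \xi(0)=\xi^\ini.}
\end{equation}
The coupling is linear and bounded. By the usual two-dimensional theory, \eqref{NS}, \eqref{comp} therefore has a unique global weak solution.

\begin{theorem}\label{mainthm}
Assume \ref{H1} and \ref{H2}. There exist $g_1,\dots,g_m\in\mathcal G$, real matrices $A_c,B_c,C_c$ and positive constants $\nu_0,\kappa,c_0,C_0$, all depending only on $b$, $L$ and $\omega$, with the following property. For every $\nu\in(0,\nu_0]$ and all initial data satisfying
$$
\boxed{\varepsilon:=\tn{w^\ini}+|\xi^\ini|\leq c_0\nu^{1/2},}
$$
the solution of \eqref{NS}, \eqref{comp} satisfies, for $t\geq0$,
\begin{align}
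\Vert w_{\neq}(t)\Vert_{L^\infty}+\Vert\rho^{1/2}\curl w_{\neq}(t)\Vert_{L^2}+|\xi(t)|&\leq C_0\varepsilon e^{-\kappa\nu^{1/3}t},\label{dec1}\\
\Vert\overline w(t)\Vert_{H^1}&\leq C_0\varepsilon e^{-\nu t},\label{dec2}
\end{align}
and
\begin{equation}\label{dec3}
\int_0^{\infty}e^{2\kappa\nu^{1/3}t}\left(\Vert w_{\neq}(t)\Vert_{L^2}^2+|u(t)|^2\right)dt\leq C_0^2\varepsilon^2.
\end{equation}
For the linearized closed loop, the same estimates hold for data of any size.
\end{theorem}

\begin{remark}
Estimate \eqref{dec3} is an inviscid damping estimate, since \eqref{dec1} alone would bound the unweighted integral only by $C\nu^{-1/3}\varepsilon^2$. In particular, the energy spent by the controller stays bounded as $\nu\to0$.
\end{remark}

The next proposition shows that control is needed, and that no strategy confined to a strip, whether open-loop or infinite-dimensional, achieves a better rate.

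\begin{proposition}\label{prop:sharp}
Assume \ref{H1} and consider the linearization of \eqref{NS}.
\begin{enumerate}[label=(\roman*)]
\item If \eqref{rayleigh} has a nonzero solution with $\Real\lambda>0$, then for small $\nu$ the uncontrolled system has an eigenvalue $\lambda_\nu$, with $\lambda_\nu\to\lambda$ as $\nu\to0$.
\item Let $J\subsetneq[0,1]$ be a closed interval and let $M\geq1$. Suppose that $\gamma>0$ and that every $w^\ini$ with $\tn{w^\ini}<\infty$ admits a force supported in $\T\times J$ for which
$$
\sup_{t\geq0}e^{\gamma t}\Vert\rho^{1/2}\curl w_{\neq}(t)\Vert_{L^2}+\Vert w_{\neq}\Vert_{L^2(0,\infty;L^2)}\leq M\tn{w^\ini}.
$$
If $\nu\leq\nu_1$, then $\gamma\leq C\nu^{1/3}$. Here $\nu_1>0$ and $C$ depend only on $b,L,J,M$.
\end{enumerate}
\end{proposition}

\subsection{Strategy of the proof}
We regard the term $ikb''\psi_k$ in \eqref{modes}, which causes the instability, as an internal feedback acting on a transport-diffusion equation. After Laplace transformation, the linearized system becomes
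$$
\widehat\psi=T_\nu(\lambda)\widehat\psi+B_\nu(\lambda)\widehat u+\text{data}.
$$

Suppose first that $\nu=0$. The transport part does not decay in vorticity, but mixing makes its stream function square integrable in time. As a result $T_0(\lambda)$ is compact and continuous \emph{up to the imaginary axis}, and can be approximated uniformly by a finite-dimensional model. This replaces the splitting into unstable and stable modes. A unique continuation argument across the critical layer gives the Hautus conditions on the closed half-plane, and Appendix \ref{app} then produces a compensator with a positive robustness margin.

For $\nu>0$, we prove that $T_\nu\to T_0$ and $B_\nu\to B_0$ uniformly on the half-plane, despite the critical layer and the boundary layers. The same compensator thus works for all small $\nu$. The nonlinearity is handled by a fixed point.

Several tools come from earlier work. The splitting into a Dirichlet part and Airy boundary layers, and the treatment of the nonlinear term, follow \cite{CLWZ}. Our space-time norm is a variant of those in \cite{CLWZ,LSZ}. Approximate solutions like the one in Lemma \ref{lem:LAP} are standard in that literature. The duality in Lemma \ref{lem:time} goes back to Kato \cite{Kato}, and the appendix follows the factorization approach to robust control \cite{Vidyasagar,CZ}. We prove the estimates in the form we need. The only nonclassical result quoted without proof is the Airy bound \eqref{airy}.

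\section{Some results on transport and diffusion in the channel}\label{sec:lin}
In this section $k\in\Lambda$ is positive; negative $k$ follow by conjugation. Function spaces are taken on $(0,1)$, $\Vert\cdot\Vert$ is the $L^2$ norm, and $\langle f,g\rangle=\int_0^1fg$ is bilinear. Constants implied by $\lesssim$ depend only on $b$ and $L$, and $\nu$ is small in terms of $b$ and $L$. We set
$$
\delta=(\nu/k)^{1/3},\qquad\mu=k\delta=\nu\delta^{-2}=(\nu k^2)^{1/3},\qquad|\varphi|_1^2=\Vert\varphi'\Vert^2+k^2\Vert\varphi\Vert^2.
$$
Note that $k\gtrsim1$, so $\delta\lesssim\nu^{1/3}\lesssim\mu$. Let $|\cdot|_{-1}$ be the norm on $H^{-1}$ dual to $|\cdot|_1$, so that $\Delta_k:H^1_0\to H^{-1}$ is an isometry. On $H^1_0$ we use the Hilbert norms
$$
e(\varphi)^2=\nu|\varphi|_1^2+\mu\Vert\varphi\Vert^2,\qquad d(\varphi)^2=e(\varphi)^2+k^2|\varphi|_{-1}^2,
$$
with dual norms $e_*$ and $n$ respectively. Then
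\begin{equation}\label{nbound}
n(f)\leq\min\left(\nu^{-1/2}|f|_{-1},\ \mu^{-1/2}\Vert f\Vert,\ k^{-1}|f|_1\right),
\end{equation}
the last bound being valid for $f\in H^1_0$. For $g\in H^1$ we write $[g]_s=\Vert g\Vert_\infty+s^{1/2}\Vert g'\Vert$.

In Sections \ref{sec:dir} and \ref{sec:bl} we assume that
\begin{equation}\label{low}
\nu k^2\leq\Vert b'\Vert_\infty,\qquad\text{so that}\qquad\mu\lesssim1,\quad\delta\lesssim k^{-1},\quad\nu^{1/4}\lesssim k^{-1/2}.
\end{equation}

\subsection{The Dirichlet problem}\label{sec:dir}
For $\Real\lambda\geq0$, let $R=R_\nu(\lambda)=(\lambda+ikb-\nu\Delta_k)^{-1}:H^{-1}\to H^1_0$. It satisfies $\langle Rf,g\rangle=\langle f,Rg\rangle$.

\begin{lemma}\label{lem:res}
For $\Real\lambda\geq0$ and $g\in H^1$, we have
\begin{gather}
e(Rg)\lesssim k^{-1/2}[g]_\delta,\label{r1}\\
|\langle Rf,g\rangle|\lesssim k^{-1}\left(\Vert fg\Vert^{1/2}|fg|_1^{1/2}+[f]_\delta[g]_\delta\right)\qquad\forall f\in H^1_0,\label{r2}\\
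d(Rf)\lesssim n(f),\qquad|\langle Rf,g\rangle|\lesssim k^{-1/2}[g]_{1/k}\,n(f)\qquad\forall f\in H^{-1}.\label{r3}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1.} We show that $e(Rf)\lesssim e_*(f)$. Let $\eta=Rf$. Pairing the equation with $\overline\eta$ and taking real parts gives $\nu|\eta|_1^2\leq e_*(f)e(\eta)$. Put $c=-\Imag\lambda/k$ and $\theta=\max(-1,\min(1,(b-c)/\delta))$. Then $e(\theta\eta)\lesssim e(\eta)$. Pairing with $\theta\overline\eta$ and taking imaginary parts gives
$$
\mu\int_{|b-c|\geq\delta}|\eta|^2\leq k\int(b-c)\theta|\eta|^2\lesssim e_*(f)e(\eta)+\nu\delta^{-1}\Vert\eta\Vert\Vert\eta'\Vert.
$$
The set $\{|b-c|<\delta\}$ has measure $\lesssim\delta$, and there we use $\Vert\eta\Vert_\infty^2\leq2\Vert\eta\Vert\Vert\eta'\Vert$. Since $\mu\delta=\nu\delta^{-1}=(\mu\nu)^{1/2}$, we obtain
$$
\mu\Vert\eta\Vert^2\lesssim e_*(f)e(\eta)+(\mu^{1/2}\Vert\eta\Vert)(\nu^{1/2}\Vert\eta'\Vert).
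$$
Young's inequality proves the claim.

\emph{Step 2.} Let $\chi=(\lambda+\mu+ikb)^{-1}$. By \ref{H1}, $\Vert\chi\Vert_\infty\leq\mu^{-1}$, $\Vert\chi\Vert^2\lesssim(k\mu)^{-1}$ and $\Vert\chi'\Vert^2\lesssim(k\nu)^{-1}$. Hence $e(\chi f)\lesssim k^{-1/2}[f]_\delta$ for $f\in H^1_0$. For such $f$,
\begin{equation}\label{ident}
Rf=\chi f+R(\mu+\nu\Delta_k)(\chi f),\qquad e_*\big((\mu+\nu\Delta_k)(\chi f)\big)\leq e(\chi f).
\end{equation}
With Step 1, this proves \eqref{r1} on $H^1_0$. For $g\in H^1$, set $g_1=g\min(1,\rho/\delta)\in H^1_0$. Then $[g_1]_\delta\lesssim[g]_\delta$ and $e_*(g-g_1)\lesssim\mu^{-1/2}\delta^{1/2}\Vert g\Vert_\infty=k^{-1/2}\Vert g\Vert_\infty$. This proves \eqref{r1} in general.

By \eqref{ident} and symmetry, $|\langle Rf,g\rangle|\leq|\langle\chi f,g\rangle|+e(\chi f)e(Rg)$. Moreover,
$$
|\langle\chi f,g\rangle|\leq\int_0^\infty\Big|\int_0^1e^{-ikbt}fg\,dy\Big|dt\lesssim k^{-1}\Vert fg\Vert^{1/2}|fg|_1^{1/2}.
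$$
The last inequality follows by taking $b$ as the variable, extending $fg/b'\in H^1_0$ by zero, and using $\Vert\widehat F\Vert_{L^1(\R)}\lesssim\Vert F\Vert_{L^2}^{1/2}\Vert F'\Vert_{L^2}^{1/2}$. This gives \eqref{r2}.

\emph{Step 3.} By the Riesz representation theorem for $d$, any $f\in H^{-1}$ can be written as $f_1+f_2$, with $f_2\in H^1_0$ and $e_*(f_1)+k^{-1}|f_2|_1\lesssim n(f)$. We have
$$
[f_2]_\delta\lesssim[f_2]_{1/k}\lesssim k^{-1/2}|f_2|_1,\qquad k\Vert f_2g\Vert\leq|f_2g|_1\lesssim|f_2|_1[g]_{1/k}.
$$
Step 1 and \eqref{r1} give $e(Rf)\lesssim n(f)$. Apply \eqref{r1} to $\langle Rf_1,g\rangle=\langle f_1,Rg\rangle$ and \eqref{r2} to $\langle Rf_2,g\rangle$. This yields the second bound in \eqref{r3}. Restricting it to $g\in H^1_0$ gives $k|Rf|_{-1}\lesssim n(f)$, which completes the first.
\end{proof}

From now on, hats denote Laplace transforms in time, which on the line $\lambda=i\tau$ are Fourier transforms. In mixed norms $L^pL^q$, the first exponent refers to time.

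\begin{lemma}\label{lem:time}
Let $\eta^\ini\in L^2$, $f\in L^2(\R;H^{-1})$ and $\mathcal N=\Vert\eta^\ini\Vert+\Vert n(f)\Vert_{L^2}$. Define $\eta$ by $\widehat\eta=R(\eta^\ini+\widehat f)$ on $\lambda=i\tau$. Then, for $g\in H^1$,
$$
\Vert\eta\Vert_{L^\infty L^2}+\Vert d(\eta)\Vert_{L^2}\lesssim\mathcal N,\qquad\Vert\langle\eta,g\rangle\Vert_{L^2}\lesssim k^{-1/2}[g]_{1/k}\,\mathcal N.
$$
\end{lemma}

\begin{proof}
Let $S=\nu\Delta_k-ikb$ with Dirichlet conditions, so that $\eta(t)=1_{t\geq0}e^{tS}\eta^\ini+\int_{-\infty}^te^{(t-s)S}f(s)\,ds$. Suppose first that $\eta^\ini=0$. The $L^2$ bounds in time follow from \eqref{r3} and Plancherel's theorem. Cutting off $f$ after time $t_0$ does not change $\eta(t_0)$, and the resulting solution satisfies $\Vert\eta(t_0)\Vert^2=2\nu\int_{t_0}^\infty|\eta|_1^2\,dt$. This gives the $L^\infty L^2$ bound. Applying this argument at $t_0=0$ to time-reversed sources, with \eqref{r3} and \eqref{r1} respectively, we get
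$$
\Big\Vert\int_0^\infty e^{tS}f(t)\,dt\Big\Vert\lesssim\Vert n(f)\Vert_{L^2},\qquad\Big\Vert\int_0^\infty a(t)e^{tS}g\,dt\Big\Vert\lesssim k^{-1/2}[g]_{1/k}\Vert a\Vert_{L^2}.
$$
Since $e^{tS}$ is symmetric for $\langle\cdot,\cdot\rangle$, the dual inequalities are the required $L^2$ bounds for $e^{tS}\eta^\ini$. Finally, $e^{tS}$ is a contraction on $L^2$.
\end{proof}

\subsection{Boundary layers}\label{sec:bl}
Define $h_0(y)=\sinh(k(1-y))/\sinh k$ and $h_1(y)=h_0(1-y)$. For $\eta\in L^2$, the function $\Delta_k^{-1}\eta$ lies in $H^2_0$ exactly when $\langle\eta,h_0\rangle=\langle\eta,h_1\rangle=0$. We have $0\leq h_0\leq e^{-ky}$ and $|h_0'|\lesssim ke^{-ky}$, so $[h_j]_{1/k}\lesssim1$. Put $\lambda_j=\lambda+ikb(j)$ for $j=0,1$.

\begin{lemma}\label{lem:slip}
In Lemma \ref{lem:time}, suppose that $\langle\eta^\ini,h_j\rangle=0$, and let $\sigma_j=\langle\widehat\eta,h_j\rangle$. Then
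$$
\Vert(1+|\lambda_j|)^{2/3}\sigma_j\Vert_{L^2_\tau}\lesssim k^{-1/2}\mathcal N.
$$
\end{lemma}

\begin{proof}
We treat $j=0$; the other wall is symmetric. The range $|\lambda_0|\leq1$ is covered by Lemma \ref{lem:time}. For $|\lambda_0|\geq1$, put $s=(\nu/|\lambda_0|)^{1/2}$, so that $ks\lesssim1$. Split $h_0=h^\sharp+h^\flat$, where $h^\flat=h_0(1-y/s)_+$ and $h^\sharp\in H^1_0$. Testing the resolvent equation with $h^\sharp$ gives
$$
\lambda_0\langle\widehat\eta,h^\sharp\rangle=-\langle\eta^\ini,h^\flat\rangle+\langle\widehat f+\nu\Delta_k\widehat\eta,h^\sharp\rangle-\langle\widehat\eta,g\rangle+\langle\widehat\eta,ik(b-b(0))h^\flat\rangle,
$$
where $g=ik(b-b(0))h_0$ is independent of $\lambda$ and satisfies $[g]_{1/k}\lesssim1$. Since $\widehat\eta$ vanishes at $y=0$, both pairings of $\widehat\eta$ involving $h^\flat$, namely the last term and $\langle\widehat\eta,h^\flat\rangle$, are $\lesssim s^{3/2}\nu^{-1/2}d(\widehat\eta)$. Also $\Vert h^\flat\Vert\leq s^{1/2}$ and
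$$
d(h^\sharp)\lesssim\nu^{1/2}s^{-1/2}+k^{-1/2}\lesssim k^{-1/2}|\lambda_0|^{1/4}.
$$
Using $\nu^{1/4}\lesssim k^{-1/2}$, we conclude that
$$
|\sigma_0|\lesssim k^{-1/2}|\lambda_0|^{-3/4}\big(n(\widehat f)+d(\widehat\eta)\big)+|\lambda_0|^{-1}|\langle\widehat\eta,g\rangle|+k^{-1/2}|\lambda_0|^{-5/4}\Vert\eta^\ini\Vert.
$$
Multiply by $|\lambda_0|^{2/3}$, take the $L^2$ norm in $\tau$, and apply Lemma \ref{lem:time}.
\end{proof}

Let $A_0(z)=\int_{e^{i\pi/6}z}^{+\infty}\mathrm{Ai}(t)\,dt$. We use the following result of \cite[Lemmas 8.1 and 8.2]{CLWZ}, based on \cite{Romanov}: the function $A_0$ has no zero in $\{\Imag z\leq0\}$, and there, for absolute constants $c,C>0$,
\begin{equation}\label{airy}
\left|\frac{A_0'(z)}{A_0(z)}\right|\leq C(1+|z|)^{1/2},\qquad\Real\frac{A_0'(z)}{A_0(z)}\leq-c(1+|z|)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:bl}
For $\Real\lambda\geq0$, there are smooth functions $W_0,W_1$ on $[0,1]$, depending continuously on $\lambda$, such that, with $r_j=(\lambda+ikb-\nu\Delta_k)W_j$,
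\begin{gather*}
\Vert W_j\Vert_{L^1}+\Vert\rho^{1/2}W_j\Vert\lesssim1,\qquad\Vert W_j\Vert\lesssim\nu^{-1/4}(1+|\lambda_j|)^{1/4},\\
|W_j|_{-1}\lesssim\delta^{1/2},\qquad n(r_j)\lesssim k^{1/2}\delta.
\end{gather*}
The matrix $\mathfrak m_{ij}=\langle W_j-Rr_j,h_i\rangle$ has diagonal entries of modulus comparable to $1$ and off-diagonal entries $O(\delta)$.
\end{lemma}

\begin{proof}
Put $\ell=(\nu/(kb'(0)))^{1/3}$ and $z=-i(\lambda_0+\nu k^2)\ell^2/\nu$, so that $\Imag z\leq0$. Define
$$
a(y)=\frac{A_0(z+y/\ell)}{A_0(z)},\qquad W_0=-a',\qquad\delta_0=\ell(1+|z|)^{-1/2}.
$$
Then $\delta_0\lesssim\delta$ and $\delta_0^{-2}\lesssim\nu^{-1}(1+|\lambda_0|)$. The Airy equation gives $r_0=ik(b-b(0)-b'(0)y)W_0$. For every $Y>0$, we have $|z+t|\geq|z|/2$ on at least a third of the interval $0\leq t\leq Y$. Integrating \eqref{airy}, we thus find $c>0$ such that
$$
|a(y)|\leq e^{-cy/\delta_0},\qquad|W_0(y)|\lesssim\delta_0^{-1}e^{-cy/\delta_0}.
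$$
The bounds on $W_0$ follow, using $|W_0|_{-1}\leq\Vert a\Vert$. Also $n(r_0)\leq\mu^{-1/2}\Vert r_0\Vert\lesssim\mu^{-1/2}k\delta^{3/2}=k^{1/2}\delta$. By \eqref{r3}, $|\langle Rr_0,h_i\rangle|\lesssim\delta$.

Convexity gives $0\leq h_1\leq y$, so $|\langle W_0,h_1\rangle|\lesssim\delta$. Next, $\langle W_0,h_0\rangle=1+\int_0^1ah_0'$. Since $h_0$ decreases from $1$ to $0$,
$$
\Big|\int_0^1ah_0'\Big|\leq1-(1-e^{-c})h_0(\delta_0),\qquad h_0(\delta_0)\geq\tfrac12e^{-k\delta_0}\gtrsim1.
$$
Hence $|\langle W_0,h_0\rangle|$ is comparable to $1$, and so is $|\mathfrak m_{00}|$ when $\nu$ is small. The function $W_1$ is constructed in the same way at $y=1$, after reflection and complex conjugation.
\end{proof}

\subsection{The no-slip problem}
We now allow every $k>0$ in $\Lambda$ and consider
\begin{equation}\label{passive}
\partial_t\eta+ikb\eta-\nu\Delta_k\eta=f,\qquad\eta=\Delta_k\psi,\quad\psi\in H^2_0,\qquad\eta(0)=\eta^\ini\in\Delta_kH^2_0.
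\end{equation}
This is a variational parabolic problem for $\psi$ in $H^2_0\subset H^1_0$, with an analytic semigroup and compact resolvent. Let $G_\nu(\lambda):f\mapsto\psi$ be the solution operator of the stationary problem in which $\partial_t$ is replaced by $\lambda$. With time norms on $(0,\infty)$, we define
\begin{multline*}
E_k(\eta)=\Vert\eta\Vert_{L^\infty L^1}+\Vert\rho^{1/2}\eta\Vert_{L^\infty L^2}+|k|\,\big\Vert|\eta|_{-1}\big\Vert_{L^2}\\
+(\nu k^2)^{1/4}\Vert\eta\Vert_{L^2L^2}+\nu^{1/3}\Vert n(\eta)\Vert_{L^2}.
\end{multline*}
The Green function of $\Delta_k$ gives $\Vert\psi'\Vert_\infty+k\Vert\psi\Vert_\infty\lesssim\Vert\eta\Vert_{L^1}$, so $E_k$ controls the velocity in $L^\infty L^\infty$.

\begin{proposition}\label{prop:noslip}
The operator $G_\nu(\lambda)$ exists for $\Real\lambda\geq0$, and $k|G_\nu(\lambda)f|_1\lesssim n(f)$. Under \eqref{low}, moreover,
\begin{equation}\label{GR}
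k|G_\nu(\lambda)f-\Delta_k^{-1}R_\nu(\lambda)f|_1\lesssim\mu^{1/2}n(f).
\end{equation}
The solution of \eqref{passive} satisfies $E_k(\eta)\lesssim\mathcal N=\Vert\eta^\ini\Vert+\Vert n(f)\Vert_{L^2}$.
\end{proposition}

\begin{proof}
\emph{Case 1: $\nu k^2\leq\Vert b'\Vert_\infty$.} The functions $W_j-Rr_j$ solve the homogeneous second-order equation, and they form a basis of its solutions because $\mathfrak m$ is invertible. The stationary problem therefore has the unique solution
\begin{equation}\label{formula}
\Delta_kG_\nu f=Rf-\sum_j\alpha_j(W_j-Rr_j),\qquad\mathfrak m\alpha=\sigma,\quad\sigma_j=\langle Rf,h_j\rangle,
\end{equation}
and $|\alpha_j|\lesssim|\sigma_j|+\delta|\sigma_{1-j}|\lesssim k^{-1/2}n(f)$. Lemmas \ref{lem:res} and \ref{lem:bl} give both bounds on $G_\nu$.

In particular the semigroup is exponentially stable. Extending $f$ and $\eta$ by zero for $t<0$, we may apply \eqref{formula} on $\lambda=i\tau$, with $\eta^\ini+\widehat f$ in place of $f$. We have $1+|\lambda_j|\lesssim k(1+|\lambda_{1-j}|)$ and $\delta k^{1/4}\lesssim1$. Lemma \ref{lem:slip} and the Cauchy--Schwarz inequality then yield
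\begin{equation}\label{alpha}
\Vert\alpha_j\Vert_{L^1_\tau}+\Vert(1+|\lambda_j|)^{1/4}\alpha_j\Vert_{L^2_\tau}\lesssim k^{-1/2}\mathcal N.
\end{equation}
Write $\eta=\eta^D+\eta^B$, where
$$
\widehat{\eta^D}=R\Big(\eta^\ini+\widehat f+\sum_j\alpha_jr_j\Big),\qquad\widehat{\eta^B}=-\sum_j\alpha_jW_j.
$$
Lemma \ref{lem:time} gives $\Vert\eta^D\Vert_{L^\infty L^2}+\Vert d(\eta^D)\Vert_{L^2}\lesssim\mathcal N$. This bounds $E_k(\eta^D)$, because $(\nu k^2)^{1/4}\lesssim\mu^{1/2}$ and $\nu^{1/3}n(\varphi)\leq\nu^{1/3}\mu^{-1}d(\varphi)\lesssim d(\varphi)$.

For $\eta^B$ we use Lemma \ref{lem:bl} and \eqref{alpha}. The first two terms of $E_k$ are bounded by Fourier inversion and the $L^1_\tau$ estimate. The fourth is bounded by Plancherel's theorem and the weighted $L^2_\tau$ estimate. Finally, $\Vert|\eta^B|_{-1}\Vert_{L^2}\lesssim\delta^{1/2}k^{-1/2}\mathcal N$, so the third and fifth terms are $\lesssim\mu^{1/2}\mathcal N$ and $\lesssim k^{-2/3}\mathcal N$.

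\emph{Case 2: $\nu k^2\geq\Vert b'\Vert_\infty$.} Here $d(\varphi)\lesssim\nu^{1/2}|\varphi|_1$, so $\nu^{-1/2}|f|_{-1}\lesssim n(f)$. Testing \eqref{passive} with $-\overline\psi$ and using $k|\psi|_1\leq\Vert\eta\Vert$, we get
$$
\tfrac12\tfrac{d}{dt}|\psi|_1^2+\nu\Vert\eta\Vert^2\leq\tfrac12\Vert b'\Vert_\infty|\psi|_1^2+|f|_{-1}|\psi|_1\leq\tfrac\nu2\Vert\eta\Vert^2+k^{-1}|f|_{-1}\Vert\eta\Vert.
$$
Hence $(\nu k^2)^{1/2}\Vert\eta\Vert_{L^2L^2}\lesssim\mathcal N$, which bounds the last three terms of $E_k$. The same computation for the stationary problem gives the existence of $G_\nu$ and its bound.

Next, test with $-\overline{D\psi}$, where $D=\partial_t+ikb$. This is justified by the usual density argument, since $D$ preserves the boundary conditions. From $\Delta_kD\psi=D\eta+ik(2b'\psi'+b''\psi)$ we obtain
$$
|D\psi|_1^2+\tfrac\nu2\tfrac{d}{dt}\Vert\eta\Vert^2\leq C\big(|\psi|_1|D\psi|_1+\nu\Vert\eta\Vert^2\big)+|f|_{-1}|D\psi|_1.
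$$
As $|\psi|_1^2\lesssim\nu\Vert\eta\Vert^2$, this gives $\frac{d}{dt}\Vert\eta\Vert^2\lesssim\Vert\eta\Vert^2+\nu^{-1}|f|_{-1}^2$. Integrating, $\Vert\eta\Vert_{L^\infty L^2}\lesssim\mathcal N$, which bounds the first two terms of $E_k$.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}\label{sec:proof}
Let $\Hb=\{\Real\lambda\geq0\}\cup\{\infty\}$ be the compactified half-plane. We denote by $\A$ the class of operator-valued functions that are norm-continuous on $\Hb$ and holomorphic in its interior, and by $\A_0$ the subclass of those vanishing at $\infty$. We write $\mathcal L$ for spaces of bounded operators.

\subsection{Convergence to the inviscid model}

\begin{lemma}\label{lem:LAP}
Fix $k\in\Lambda$. As $\nu\to0$, $R_\nu(\lambda)$ converges in $\mathcal L(H^1_0,H^{-1})$, uniformly on $\Hb$, to a function $R_0\in\A_0$ with compact symmetric values. For $\Real\lambda>0$, we have $R_0(\lambda)f=f/(\lambda+ikb)$.
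\end{lemma}

\begin{proof}
Constants may depend on $k$ here. Let $f,g\in C_c^\infty(0,1)$ and set
$$
\eta^a(t)=\exp\big(-ikbt-\nu k^2t-\tfrac13\nu k^2(b')^2t^3\big)f,\qquad r=(\partial_t+ikb-\nu\Delta_k)\eta^a.
$$
The terms of order $\nu t^2$ cancel in $r$. With constants depending on $f$, this leaves
$$
\Vert r(t)\Vert\lesssim\nu(1+t+\nu t^4+\nu^2t^6)e^{-c\nu t^3},\qquad\Vert r\Vert_{L^1L^2}\lesssim\nu^{1/3}.
$$
Now $R_\nu f=\widehat{\eta^a}-R_\nu\widehat r$, and \eqref{nbound}, \eqref{r3} give $|\langle R_\nu\widehat r,g\rangle|\lesssim\nu^{1/6}$. Two integrations by parts in $y$ give $|\langle\eta^a(t),g\rangle|\lesssim(1+t)^{-2}$, uniformly in $\nu$. By dominated convergence,
$$
\langle R_\nu(\lambda)f,g\rangle\longrightarrow\int_0^\infty e^{-\lambda t}\langle e^{-ikbt}f,g\rangle\,dt\qquad\text{uniformly on }\Hb.
$$

For $\epsilon\in(0,1)$, the unit ball of $H^1_0$ has a finite $\epsilon$-net for the uniform norm, consisting of $C_c^\infty$ functions in that ball. By \eqref{r2}, replacing $f$ and $g$ in the ball by their nearest points in the net changes $\langle R_\nu f,g\rangle$ by $O(\epsilon^{1/2}+\delta^{1/2})$, uniformly in $\lambda$. Thus $R_\nu$ is uniformly Cauchy in $\mathcal L(H^1_0,H^{-1})$ as $\nu\to0$. Each $R_\nu$ belongs to $\A_0$ as a function with values in $\mathcal L(L^2)$, and $H^1_0\subset L^2$ is compact. The stated properties pass to the limit.
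\end{proof}

Let $X$ be the space of complex functions $\psi\in H^1_0(\Omega)$ with zero mean in $x$, normed by $\Vert\psi\Vert_X^2=\sum_{k\in\Lambda}|\psi_k|_1^2$. Put $G_0=\Delta_k^{-1}R_0$. Given $g_1,\dots,g_m\in\mathcal G$ and $\nu\geq0$, define
\begin{gather*}
(T_\nu(\lambda)\psi)_k=G_\nu(\lambda)(ikb''\psi_k),\qquad(B_\nu(\lambda)u)_k=\sum_ju_jG_\nu(\lambda)(\curl g_j)_k,\\
(\mathcal C\psi)_j=\int_\Omega(\partial_y\psi,-\partial_x\psi)\cdot g_j.
\end{gather*}

\begin{lemma}\label{lem:conv}
The functions $T_0$ and $B_0$ belong to $\A_0$, and $T_0$ has compact values in $\mathcal L(X)$. As $\nu\to0$, $T_\nu\to T_0$ and $B_\nu\to B_0$ in operator norm, uniformly on $\Real\lambda\geq0$.
\end{lemma}

\begin{proof}
For fixed $k$, \eqref{GR} and Lemma \ref{lem:LAP} show that $G_\nu\to G_0$ uniformly in $\mathcal L(H^1_0)$. By Proposition \ref{prop:noslip} and \eqref{nbound}, $|G_\nu f|_1\lesssim k^{-2}|f|_1$ for $f\in H^1_0$, and this bound persists at $\nu=0$. The $k$-th block of $T_\nu$ thus has norm $\lesssim|k|^{-1}$. Since also $\curl g_j\in X$, the contribution of large $|k|$ to $T_\nu$ and $B_\nu$ is uniformly small.
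\end{proof}

\subsection{Choice of the actuators and sensors}

\begin{lemma}\label{lem:uc}
Let $k\in\Lambda$, $\Real\lambda\geq0$, and let $\varphi\in H^1_0$ satisfy $\Delta_k\varphi=ikb''R_0(\lambda)\varphi$. If $\varphi$ or $R_0(\lambda)\varphi$ vanishes on a nonempty open interval, then $\varphi=0$.
\end{lemma}

\begin{proof}
By continuity in $\lambda$, $(\lambda+ikb)R_0\varphi=\varphi$. So $\varphi$ vanishes on an interval in both cases. Away from the zeros of $\lambda+ikb$, the function $\varphi$ solves a regular linear differential equation of second order. If there is no zero in $(0,1)$, we are done.

Otherwise there is exactly one zero $y_c$, and $\varphi$ vanishes on one side of it. Then $\varphi(y_c)=0$, and Hardy's inequality gives $\varphi/(\lambda+ikb)\in L^2$. Dominated convergence in $R_0(\lambda+\epsilon)\varphi$, as $\epsilon\downarrow0$, shows that $R_0(\lambda)\varphi=\varphi/(\lambda+ikb)$. Hence $\varphi\in H^2$ and $\varphi'(y_c)=0$. The equation now implies $|\varphi''(y)|\leq C\sup|\varphi'|$, the supremum being taken between $y_c$ and $y$. Therefore $\varphi=0$ near $y_c$, and then everywhere.
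\end{proof}

\begin{lemma}\label{lem:hautus}
One can choose $g_1,\dots,g_m\in\mathcal G$ such that, for every $\lambda\in\Hb$,
\begin{equation}\label{hautus}
\mathrm{Ran}(I-T_0(\lambda))+\mathrm{Ran}\,B_0(\lambda)=X,\qquad\ker(I-T_0(\lambda))\cap\ker\mathcal C=\{0\}.
\end{equation}
\end{lemma}

\begin{proof}
At $\lambda=\infty$ there is nothing to prove. Fix a finite $\lambda$. The operator $I-T_0(\lambda)$ is Fredholm, and its blocks are invertible for large $|k|$. So its kernel and the annihilator of its range are finite-dimensional, and their elements have finitely many modes.

Let $\psi$ belong to the kernel. Multiplication by $b''$ commutes with $R_0$, so each $\psi_k$ satisfies the equation of Lemma \ref{lem:uc}. Suppose that $\int(\partial_y\psi,-\partial_x\psi)\cdot g=0$ for all $g\in\mathcal G$. Taking $g=\partial_x\widetilde g$ with $\widetilde g\in C_c^\infty(\omega;\R^2)$ gives $\partial_x^2\psi=0$ in $\omega$. As $\psi$ is a trigonometric polynomial in $x$ with no zero mode, each $\psi_k$ vanishes on $\omega_2$. Hence $\psi=0$.

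Next, let the functional $\psi\mapsto\sum_k\langle\Delta_k\varphi_k,\psi_k\rangle$, with $\varphi_k\in H^1_0$, annihilate the range. By symmetry of $R_0$, each $\varphi_k$ satisfies the equation of Lemma \ref{lem:uc}. The value of the functional on $G_0\curl g$ is $L^{-1}\int_\Omega\zeta\curl g$, where $\zeta=\sum_k(R_0\varphi_k)e^{-ikx}$. If this vanishes for all $g\in\mathcal G$, then $\partial_x^2\zeta=0$ in $\omega$. Each $R_0\varphi_k$ then vanishes on $\omega_2$, so the functional is zero.

It follows that finitely many elements of $\mathcal G$ achieve \eqref{hautus} at $\lambda$. The two conditions say that the row $(I-T_0,B_0)$ is onto and that the column formed by $I-T_0$ and $\mathcal C$ is bounded below. Both are open in $\lambda$, and both persist when fields are added. We conclude by compactness of $\Hb$.
\end{proof}

\subsection{Proof of Theorem \ref{mainthm}}
Fix the fields of Lemma \ref{lem:hautus}. Let $(A_c,B_c,C_c)$ be the compensator that Proposition \ref{prop:comp} of the appendix associates with $(T_0,B_0,\mathcal C)$. None of these objects depends on $\nu$. Implied constants may now depend on them, and the norms of Section \ref{sec:lin} are formed with $|k|$ for each mode.

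\begin{lemma}\label{lem:closed}
Consider the linear closed loop obtained by replacing the last term of \eqref{modes} with a source $f_k$ and adding a source $q$ to the equation for $\xi$. For small $\nu$,
$$
\sum_{k\in\Lambda}E_k(\eta_k)+\Vert\xi\Vert_{L^2\cap L^\infty}\lesssim\mathcal S:=\sum_{k\in\Lambda}\left(\Vert\eta_k^\ini\Vert+\Vert n(f_k)\Vert_{L^2}\right)+|\xi^\ini|+\Vert q\Vert_{L^2}.
$$
\end{lemma}

\begin{proof}
Let $\psi^\circ_k$ solve \eqref{passive} with data $\eta_k^\ini$ and $f_k$. Proposition \ref{prop:noslip} gives $\Vert\psi^\circ\Vert_{L^2X}\lesssim\mathcal S$. The Laplace transform of the closed loop is
$$
\widehat\psi=T_\nu\widehat\psi+B_\nu C_c\widehat\xi+\widehat{\psi^\circ},\qquad\lambda\widehat\xi=A_c\widehat\xi+B_c\mathcal C\widehat\psi+\widehat q+\xi^\ini.
$$
By Lemma \ref{lem:conv} and Proposition \ref{prop:comp}, for small $\nu$ this system has a solution in the Hardy space of the half-plane, of norm $\lesssim\mathcal S$. By the Paley--Wiener theorem, its inverse transform is the solution of the linear closed loop. Thus $\Vert\psi\Vert_{L^2X}+\Vert\xi\Vert_{L^2}\lesssim\mathcal S$. The equation for $\xi$ bounds $\dot\xi$ in $L^2$, hence $\xi$ in $L^\infty$.

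Apply Proposition \ref{prop:noslip} to each mode, with the whole right-hand side as the source. Since $n(ikb''\psi_k)\lesssim|\psi_k|_1$, we get
$$
E_k(\eta_k)\lesssim\Vert\eta_k^\ini\Vert+\Vert n(f_k)\Vert_{L^2}+\big\Vert|\psi_k|_1\big\Vert_{L^2}+\Vert\xi\Vert_{L^2}\sum_j|(\curl g_j)_k|_1.
$$
In particular, each $E_k$ is finite. The third term is at most $E_k/|k|$, so it is absorbed when $|k|$ exceeds a constant independent of $\nu$. For the finitely many other modes it is $\lesssim\mathcal S$. The last term is summable in $k$, because the $g_j$ are smooth.
\end{proof}

Let $\gamma=\kappa\nu^{1/3}$, with $\kappa\in(0,1)$ to be chosen, and take $\nu$ so small that $\nu\leq\gamma$. Put $\widetilde\eta_k=e^{\gamma t}\eta_k$ for $k\in\Lambda$, and $\widetilde\xi=e^{\gamma t}\xi$. These solve the system of Lemma \ref{lem:closed} with
\begin{equation}\label{sources}
f_k=\gamma\widetilde\eta_k-e^{\gamma t}(\dive(\eta w))_k,\qquad q=\gamma\widetilde\xi.
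\end{equation}
We seek $Z=((\widetilde\eta_k),\overline w,\widetilde\xi)$, corresponding to real fields with no-slip conditions, in the Banach space normed by
$$
\Vert Z\Vert=\sum_{k\in\Lambda\cup\{0\}}\mathcal E_k+\Vert\widetilde\xi\Vert_{L^2\cap L^\infty},\qquad\mathcal E_k=E_k(\widetilde\eta_k)\ \ (k\in\Lambda),\qquad\mathcal E_0=\sup_{t\geq0}e^{\nu t}\Vert\partial_y\overline w\Vert.
$$
Let $\Phi(Z)$ be the solution of the linear closed loop and of \eqref{mean}, with the given initial data and with sources computed from $Z$. The last term of $E_k$ shows that the linear terms in \eqref{sources} contribute $O(\kappa\Vert Z\Vert)$ to $\mathcal S$.

We now estimate the quadratic terms. For $k\in\Lambda$,
$$
(\dive(\eta w))_k=\sum_{k_1+k_2=k}\left(\partial_y(w^y_{k_1}\eta_{k_2})+ik\,w^x_{k_1}\eta_{k_2}\right).
$$
At least one of $k_1,k_2$ is nonzero, and that factor absorbs the weight $e^{\gamma t}$. We use repeatedly that $|\varphi|\leq\rho^{1/2}\Vert\varphi'\Vert$ for $\varphi\in H^1_0$.
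\begin{itemize}
\item In the first term we may assume $k_1\neq0$, and $w^y_{k_1}=-ik_1\psi_{k_1}$. Thus
\begin{equation}\label{nl1}
\Vert w^y_{k_1}\eta_{k_2}\Vert\leq|k_1|\,\Vert\psi_{k_1}'\Vert\,\Vert\rho^{1/2}\eta_{k_2}\Vert,\qquad\Vert e^{\gamma t}w^y_{k_1}\eta_{k_2}\Vert_{L^2L^2}\leq\mathcal E_{k_1}\mathcal E_{k_2}.
\end{equation}
We combine this with $n(\partial_yF)\leq\nu^{-1/2}\Vert F\Vert$.
\item In the second term, suppose that $|k|\leq2|k_1|$. Then $k_1\neq0$ and, for $\varphi\in H^1_0$,
$$
|\langle kw^x_{k_1}\eta_{k_2},\varphi\rangle|\leq2|k_1|\,\Vert\psi_{k_1}'\Vert\,\Vert\rho^{1/2}\eta_{k_2}\Vert\,\Vert\varphi'\Vert.
$$
We combine this with $n\leq\nu^{-1/2}|\cdot|_{-1}$.
\item Suppose instead that $|k|>2|k_1|$, so that $|k_2|\geq|k|/2$. By \eqref{nbound},
$$
n(kF)\leq\nu^{-1/2}\min(1,\mu)\Vert F\Vert\leq\nu^{-1/2}(\nu k^2)^{1/4}\Vert F\Vert.
$$
We combine this with $\Vert w^x_{k_1}\Vert_{L^\infty L^\infty}\lesssim\mathcal E_{k_1}$ and $(\nu k^2)^{1/4}\Vert\widetilde\eta_{k_2}\Vert_{L^2L^2}\lesssim\mathcal E_{k_2}$.
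\end{itemize}
In each case, the $L^2$ norm in time of $n$ of the weighted term is $\lesssim\nu^{-1/2}\mathcal E_{k_1}\mathcal E_{k_2}$. Summing over $k_1,k_2$ gives $O(\nu^{-1/2}\Vert Z\Vert^2)$.

For the mean flow, test \eqref{mean} with $-\partial_y^2\overline w$ and use $\Vert\partial_y^2\overline w\Vert\geq\pi\Vert\partial_y\overline w\Vert$. This gives
$$
e^{2\nu t}\Vert\partial_y\overline w(t)\Vert^2\leq\Vert\partial_y\overline w(0)\Vert^2+\nu^{-1}\int_0^te^{2\nu s}\Vert(w^y\eta)_0\Vert^2\,ds.
$$
Since \eqref{nl1} also holds for $k_2=-k_1$, and $\nu\leq\gamma$, the last term is $\lesssim\nu^{-1}\Vert Z\Vert^4$.

All these estimates are bilinear. Together with Lemma \ref{lem:closed}, they give a constant $C_1$, independent of $\nu$ and $\kappa$, such that
\begin{align*}
\Vert\Phi(Z)\Vert&\leq C_1\left(\varepsilon+\kappa\Vert Z\Vert+\nu^{-1/2}\Vert Z\Vert^2\right),\\
\Vert\Phi(Z)-\Phi(Z')\Vert&\leq C_1\left(\kappa+\nu^{-1/2}(\Vert Z\Vert+\Vert Z'\Vert)\right)\Vert Z-Z'\Vert.
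\end{align*}
We may assume $C_1\geq1$. Choose $\kappa=1/(4C_1)$ and $c_0=1/(16C_1^2)$. If $\varepsilon\leq c_0\nu^{1/2}$, then $\Phi$ is a contraction of the ball of radius $2C_1\varepsilon$. Its fixed point has a velocity in $L^\infty(0,\infty;L^2)\cap L^2_{\mathrm{loc}}([0,\infty);H^1_0)$, so it is the unique weak solution of \eqref{NS}, \eqref{comp}. The bound $\Vert Z\Vert\leq2C_1\varepsilon$ implies \eqref{dec1}--\eqref{dec3}. For the linearized system the quadratic terms are absent, and no smallness is needed. This proves Theorem \ref{mainthm}. \qed

\subsection{Proof of Proposition \ref{prop:sharp}}
(i) The operator $I-T_0(\lambda)$ is not injective. By the analytic Fredholm theorem, $I-T_0$ is invertible on the boundary of any sufficiently small disc centered at $\lambda$. By Lemma \ref{lem:conv}, the inverses of $I-T_\nu$ are uniformly bounded on that boundary for small $\nu$. Suppose that $I-T_\nu$ were invertible throughout the disc along a sequence $\nu\to0$. The maximum principle would bound the inverses at $\lambda$, and $I-T_0(\lambda)$ would be invertible. Hence, for all small $\nu$, the Fredholm operator $I-T_\nu$, of index zero, has a kernel at some point of the disc. That point is an eigenvalue of the uncontrolled linearized system.

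(ii) Fix $k>0$ in $\Lambda$ and a nonzero real $\varphi\in C_c^\infty((0,1)\setminus J)$. For $a\geq1$, take the datum with stream function $2\Real(a^{-2}\varphi e^{-iab+ikx})$. Then $\tn{w^\ini}\lesssim1$ and $\eta_k(0)=-(b')^2\varphi e^{-iab}+O(a^{-1})$. Put $\zeta(t)=\varphi e^{i(a+kt)b}$. The force vanishes near the support of $\zeta$, so
$$
\frac{d}{dt}\langle\eta_k,\zeta\rangle=\langle ikb''\psi_k,\zeta\rangle+\nu\langle\eta_k,\Delta_k\zeta\rangle.
$$
Integration by parts bounds the first term by $C|\psi_k|_1/(a+t)$. The second is bounded by $CM\nu(a+t)^2$. Integrating in time and using the hypothesis, we find $c>0$ such that
$$
CMe^{-\gamma t}\geq|\langle\eta_k(t),\zeta(t)\rangle|\geq c-CM\left(a^{-1/2}+\nu(a+t)^3\right).
$$
Fix $a$ large, and then take $t=c'\nu^{-1/3}$ with $c'$ small. For small $\nu$ the right-hand side is at least $c/2$. Thus $\gamma t$ is bounded, which is the claim. \qed

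\section{Conclusion and perspectives}\label{sec:ccl}
For a monotone shear flow, a finite-dimensional compensator that stabilizes the inviscid model in an input-output sense also stabilizes the nonlinear viscous flow at every large Reynolds number. No uniform spectral gap is needed, because mixing takes care of the part of the flow that the compensator neglects. We end with some questions that our proof leaves open.
\begin{itemize}
\item The number of actuators and the order of the compensator come from compactness arguments. It would be useful to bound them in terms of $b$, $L$ and $\omega$.
\item The rate $\nu^{1/3}$ is optimal, but we do not claim that the radius $\nu^{1/2}$ is. It matches the thresholds proved for stable flows in \cite{CLWZ,LSZ}.
\item Our actuators are internal. With blowing and suction, the normal velocity does not vanish at the wall and \eqref{nl1} fails. The corresponding threshold is unknown to us.
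\item Monotonicity is used throughout Lemma \ref{lem:res}. Jets, wakes and Poiseuille flow would require a separate analysis near the critical points of the profile.
\item For the nonlinear Euler equations, one may ask whether the same compensator produces inviscid damping of small Gevrey perturbations.
\end{itemize}

\appendix
\section{Appendix: a robust finite-dimensional compensator}\label{app}
Let $X$ be the complexification of a separable real Hilbert space. An operator function $F$ is called real if $F(\overline\lambda)=\overline{F(\lambda)}$, where the bar on the right is conjugation with respect to the real structures. The functions $T_0$, $B_0$ and the operator $\mathcal C$ of Section \ref{sec:proof} are real. We denote by $\mathcal H^2$ the Hardy space of the right half-plane. The following lemma is a form of Allan's theorem \cite{Allan}; we recall its short proof.

\begin{lemma}\label{lem:allan}
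Let $X_1$ be a Hilbert space and let $F\in\A$ take values in $\mathcal L(X_1,X)$. If $F(\lambda)$ is onto for every $\lambda\in\Hb$, then $F$ has a right inverse in $\A$.
\end{lemma}

\begin{proof}
The variable $z=(1-\lambda)/(1+\lambda)$ identifies $\Hb$ with the closed unit disc. Let $\mathfrak B$ be the Banach algebra of $\mathcal L(X)$-valued functions in $\A$. If the conclusion fails, the products $FG$, with $G\in\A$, lie in a maximal right ideal $\mathfrak I$ of $\mathfrak B$, which is closed. By Schur's lemma, the central element $z$ acts on the simple module $\mathfrak B/\mathfrak I$ as a scalar $z_0$, with $|z_0|\leq1$. Thus $(z-z_0)\mathfrak B\subset\mathfrak I$. By density of polynomials, $\mathfrak I$ contains every function vanishing at $z_0$. If $G$ is a constant right inverse of $F(z_0)$, then both $I-FG$ and $FG$ belong to $\mathfrak I$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:comp}
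Let $T_0,B_0\in\A_0$ be real, with $T_0(\lambda)$ compact on $X$ and $B_0(\lambda)\in\mathcal L(\C^m,X)$. Let $\mathcal C\in\mathcal L(X,\C^m)$ be real, and assume \eqref{hautus} on $\Hb$. There exist real matrices $A_c,B_c,C_c$ and constants $\epsilon_*,C_*>0$ with the following property. Let $T,B$ be holomorphic on $\Real\lambda>0$, with $\Vert T-T_0\Vert_\infty+\Vert B-B_0\Vert_\infty\leq\epsilon_*$. Then, for all $\psi^\circ,q\in\mathcal H^2$ and every vector $\xi^\ini$, the system
\begin{equation}\label{abstract}
\psi=T\psi+BC_c\xi+\psi^\circ,\qquad\lambda\xi=A_c\xi+B_c\mathcal C\psi+q+\xi^\ini
\end{equation}
has a solution satisfying $\Vert(\psi,\xi)\Vert_{\mathcal H^2}\leq C_*(\Vert\psi^\circ\Vert_{\mathcal H^2}+\Vert q\Vert_{\mathcal H^2}+|\xi^\ini|)$.
\end{proposition}

\begin{proof}
\emph{Step 1: an infinite-dimensional compensator.} Apply Lemma \ref{lem:allan} to the row $(I-T_0,-B_0)$ and to the row $(I-T_0(\overline\lambda)^*,\mathcal C^*)$. We obtain $P,Q,\widetilde P,\widetilde Q\in\A$ with
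$$
(I-T_0)P-B_0Q=I,\qquad\widetilde P(I-T_0)+\widetilde Q\mathcal C=I.
$$
Averaging with the conjugate solutions makes these functions real. The pair $(I+PT_0,QT_0)$ also solves the first identity. We may therefore assume that $Q$ and $P-I$ belong to $\A_0$ and have compact values. The same then holds for $K=P-I-\widetilde PB_0Q$. Set
$$
\mathcal M=\begin{pmatrix}I-T_0&-B_0Q\\-\widetilde Q\mathcal C&I+K\end{pmatrix}.
$$
If $\mathcal M(\lambda)(\psi,v)=0$, then
$$
Pv=\widetilde PB_0Qv+\widetilde Q\mathcal C\psi=\widetilde P(I-T_0)\psi+\widetilde Q\mathcal C\psi=\psi.
$$
Hence $v=(I-T_0)Pv-B_0Qv=0$, and $\psi=0$. As $\mathcal M-I$ is compact, $\mathcal M$ is invertible at each point of $\Hb$. Its inverse is uniformly bounded by continuity.

\emph{Step 2: reduction.} Let $\Pi_r$ be real orthogonal projections onto finite-dimensional subspaces $X_r$ increasing to a dense subspace of $X$. The values of $K$, $Q$ and $\widetilde Q$ form compact sets of compact operators. Thus $\Pi_rK\Pi_r$, $Q\Pi_r$ and $\Pi_r\widetilde Q$ converge uniformly to them. Fix $r$ large, and approximate these three matrix functions uniformly by real polynomials $K_r,Q_r,\widetilde Q_r$ in $(1-\lambda)/(1+\lambda)$, keeping $K_r(\infty)=0$ and $Q_r(\infty)=0$. If the approximation is close enough and $\epsilon_*$ is small enough, then
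$$
\mathcal M'=\begin{pmatrix}I-T&-BQ_r\\-\widetilde Q_r\mathcal C&I+K_r\end{pmatrix}
$$
has a holomorphic inverse on $\Real\lambda>0$, bounded independently of $T$ and $B$.

\emph{Step 3: realization.} Choose a real realization, with $A_1$ Hurwitz,
$$
\begin{pmatrix}-K_r&\widetilde Q_r\\Q_r&0\end{pmatrix}=\begin{pmatrix}C_1\\C_2\end{pmatrix}(\lambda-A_1)^{-1}\begin{pmatrix}B_1&B_2\end{pmatrix}+\begin{pmatrix}0&D\\0&0\end{pmatrix}
$$
on $X_r\times\C^m$. Define $A_c=A_1+B_1C_1$, $B_c=B_2+B_1D$ and $C_c=C_2$. Put $\zeta=(\lambda-A_1)^{-1}(q+\xi^\ini)\in\mathcal H^2$, and solve
$$
\mathcal M'(\psi,v)=(\psi^\circ+BC_2\zeta,\ C_1\zeta)
$$
in $\mathcal H^2$. The second row shows that $v$ takes values in $X_r$. Set $\xi=\zeta+(\lambda-A_1)^{-1}(B_1v+B_2\mathcal C\psi)$. Then $C_1\xi+D\mathcal C\psi=v$ and $C_2\xi=C_2\zeta+Q_rv$. These identities give \eqref{abstract}, and the estimate follows from the bound on the inverse of $\mathcal M'$.
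\end{proof}

\end{document}
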